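\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\pp}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\inv}{^{-1}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}

\numberwithin{equation}{section}

\title{New prime Fano fourfolds by gluing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Fano manifold is prime if its Picard group is generated by the anticanonical class. Prime Fano fourfolds are not classified: the most recent count gives 35 known families, of degree at most 116.\\
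We construct seventeen new families, by gluing two fourfolds along a weak Fano threefold and smoothing the union. One of them has degree 117, two have a non trivial intermediate Jacobian and three are of K3 type.
\par\medskip
\noindent{\em keywords:} Fano fourfold, smoothing, normal crossings, Sarkisov link
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A smooth Fano variety $X$ is called {\em prime} if $\Pic(X)=\Z K_X$. There are ten families of prime Fano threefolds, and the general member of each is a weighted complete intersection or the zero locus of a section of a homogeneous vector bundle on a Grassmannian (cf.~\cite{Mu89}, \cite{IP99}). In dimension four the classification is open. Two basic questions are how much is missed by the constructions that suffice for threefolds, and how large the degree $K_X^4$ can be.

K\"uchle listed the prime Fano fourfolds that are weighted complete intersections, and those cut out in Grassmannians by completely reducible homogeneous bundles (\cite{Ku97}, \cite{Ku95}). Further examples of small degree were given by Qureshi (\cite{Qu21}). Recently Frassineti (\cite{Fra26}) has extended K\"uchle's classification to the Grassmannians of all Dynkin types. He finds three more families and counts 35 known ones in total (see also \cite{Wa26}). The degrees larger than 25 that occur among them are
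\begin{equation}\label{eq: known}
28,\ 32,\ 33,\ 36,\ 42,\ 56,\ 57,\ 61,\ 66,\ 72,\ 116.
\end{equation}

In this paper we construct prime Fano fourfolds from birational maps of threefolds. Our main result is the following:

\begin{thm}\label{thm: main}
For each row of Table \ref{tab: main} there is a smooth prime Fano fourfold $X$ with the given invariants and with $|-K_X|$ base point free. In the last column $Y\in |-K_X|$ is a smooth divisor.
\end{thm}

\begin{table}[ht]
\caption{The prime Fano fourfolds}\label{tab: main}
\begin{tabular}{r|rrrrrr}
No. & $K_X^4$ & $h^0(-K_X)$ & $h^{1,2}$ & $h^{1,3}$ & $h^{2,2}$ & $e(Y)$\\ \hline
1 & 117 & 30 & 0 & 0 & 5 & $-72$\\
2 & 96 & 26 & 0 & 0 & 10 & $-76$\\
3 & 86 & 24 & 0 & 0 & 14 & $-80$\\
4 & 77 & 22 & 1 & 0 & 10 & $-70$\\
5 & 76 & 22 & 0 & 0 & 16 & $-80$\\
6 & 72 & 21 & 3 & 0 & 8 & $-72$\\
7 & 62 & 19 & 0 & 0 & 19 & $-78$\\
8 & 58 & 18 & 3 & 0 & 10 & $-68$\\ \hline
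9 & 52 & 17 & 0 & 1 & 28 & $-84$\\
10 & 47 & 16 & 0 & 3 & 40 & $-90$\\
11 & 43 & 15 & 0 & 1 & 31 & $-84$\\
12 & 39 & 14 & 0 & 1 & 31 & $-80$\\
13 & 38 & 14 & 0 & 4 & 48 & $-92$\\
14 & 34 & 13 & 0 & 5 & 53 & $-90$\\
15 & 34 & 13 & 0 & 3 & 44 & $-88$\\
16 & 30 & 12 & 0 & 3 & 45 & $-86$\\
17 & 29 & 12 & 0 & 8 & 71 & $-100$\\
18 & 26 & 11 & 0 & 2 & 42 & $-84$
\end{tabular}
\end{table}

No.~6 has the same invariants as one of the families of \cite{Fra26}, and we do not count it as new. The other seventeen rows give pairwise distinct deformation families whose degrees do not appear in \eqref{eq: known}. So there are at least 52 families of prime Fano fourfolds, and 116 is not the maximal degree. By \cite{Ku95} and \cite{Fra26}, none of the seventeen is obtained from a globally generated completely reducible homogeneous bundle on a Grassmannian of any Dynkin type. Nos.~9, 11 and 12 have $h^{1,3}=1$, as do cubic fourfolds and K\"uchle's fourfolds of type (c5). We do not claim that the list is now complete, nor that 117 is the maximal degree.

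Each of our fourfolds is a smoothing of the union of two smooth fourfolds glued along a divisor $S$. Smoothing normal crossing varieties goes back to Friedman (\cite{Fr83}). It has been used to construct Calabi--Yau threefolds (\cite{KN94}, \cite{Ty04}, \cite{Le10}), and the Fano case has been studied by Tziolas (\cite{Tz15}). Here it is important that the anticanonical class of the union is allowed to be non ample. This lets us take as $S$ the central threefold of a Sarkisov link, from the lists of \cite{Ta89}, \cite{JPR11} and \cite{CM13}. For Nos.~1--8 the two fourfolds are built from the two sides of the link. For Nos.~9--18 the second fourfold is obtained from a surface in the anticanonical model of $S$, in a way related to Kapustka's construction of Calabi--Yau threefolds (\cite{Ka15}).

In section 2 we prove a smoothing criterion and compute the invariants of the smoothing. In section 3 we introduce the threefolds $S$, and in section 4 we embed them in fourfolds with a prescribed normal bundle. In section 5 we prove Theorem \ref{thm: main}. The appendix contains the existence proof for ten of the threefolds.

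\medskip
\noindent{\bf Notation and Conventions.}
We work over $\C$. We do not distinguish between line bundles and divisor classes, $\pp(\mathcal E)$ is the bundle of rank one quotients of $\mathcal E$, and $e(\cdot)$ is the topological Euler number. We denote by $Q\subset\pp^4$ a smooth quadric. For $i=3,4,5$ we denote by $V_i$, resp.\ $W_i$, a smooth del Pezzo threefold, resp.\ fourfold, of degree $i$: a cubic, an intersection of two quadrics, or a linear section of $\Gr(2,5)$. We denote by $U_i$ a prime Fano threefold of degree $i$.

We use the following standard values. For $i=3,4,5$ one has $h^{1,2}(V_i)=5,2,0$, $e(W_i)=27,12,6$, $h^{1,3}(W_i)=1,0,0$ and $b_3(W_i)=0$. For $i=6,8,10,18,22$ one has $h^{1,2}(U_i)=20,14,10,2,0$.

\section{Smoothing the union of two fourfolds}\label{sec: smoothing}

In this section $Z_1$, $Z_2$ are smooth projective fourfolds and $S$ is a smooth connected threefold, embedded as a divisor in both. We let $X_0:=Z_1\sqcup_S Z_2$ be the push-out, a variety with normal crossings along $S$, and we set
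$$H_i:=-(K_{Z_i}+S),\qquad H:=-K_S=H_i|_S.$$

\subsection{A smoothing criterion}

A line bundle $L$ on a smooth projective variety $Z$ is {\em lef} if a positive power of it is globally generated and defines a semismall map. This means that for every $j$ the points with a $j$-dimensional fiber form a set of dimension $\le \dim Z-2j$. By \cite[Thm.~2.4]{EV89} (cf.~\cite[Rem.~2.1.8]{dCM02}), if $L$ is lef then
\begin{equation}\label{eq: KAN}
H^q(Z,\Omega^p_Z\otimes L)=0\quad\text{for } p+q>\dim Z.
\end{equation}

\begin{thm}\label{thm: smoothing}
Assume that:
\begin{enumerate}[\rm (a)]
\item $N_{S|Z_1}\otimes N_{S|Z_2}\cong\OO_S$;
\item $H_1$, $H_2$ and $H$ are globally generated and lef;
\item $mH_1-S$ and $mH_2+S$ are ample for $m\gg0$.
\end{enumerate}
Then $X_0$ is the central fiber of a projective family $\mathcal X$ over a disc, with smooth total space, whose other fibers $X$ are smooth Fano fourfolds with $|-K_X|$ base point free.
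\end{thm}

\begin{proof}
We use the description of $T_{X_0}$ and of $\mathcal T^1_{X_0}=\mathcal Ext^1(\Omega_{X_0},\OO_{X_0})$ in terms of the gluing (\cite[Thms.~1.1 and 1.2]{FFP}; for simple normal crossings see also \cite{Fr83}). One has $\mathcal T^1_{X_0}\cong N_{S|Z_1}\otimes N_{S|Z_2}$, and a local section of $T_{X_0}$ is a pair of vector fields on $Z_1$ and $Z_2$ that are tangent to $S$ and agree on $S$. So there is an exact sequence
$$0\to T_{Z_1}(-S)\to T_{X_0}\to T_{Z_2}(-\log S)\to 0.$$
The first term is $\Omega^3_{Z_1}\otimes H_1$. The last one is $\Omega^3_{Z_2}(\log S)\otimes H_2$, which by the residue sequence is an extension of $\Omega^2_S\otimes H$ by $\Omega^3_{Z_2}\otimes H_2$. Hence $H^2(T_{X_0})=0$ by \eqref{eq: KAN}. Since $-K_S$ is nef and big, (a) gives $H^1(\mathcal T^1_{X_0})=H^1(\OO_S)=0$.

We now argue as in \cite{Tz10}. By the local to global spectral sequence, $\Ext^2(\Omega_{X_0},\OO_{X_0})=0$ and the map $\Ext^1(\Omega_{X_0},\OO_{X_0})\to H^0(\mathcal T^1_{X_0})$ is surjective. So the Kuranishi space of $X_0$ is smooth and contains a disc whose tangent vector maps to a nowhere vanishing section of $\mathcal T^1_{X_0}$. Near $S$ the family $\mathcal X$ over this disc has local equation $uv=t$. After shrinking the disc, $\mathcal X$ and the fibers $X$ over $t\ne0$ are smooth.

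The line bundle $-mK_{\mathcal X}+Z_1$ restricts to $mH_1-S$ on $Z_1$ and to $mH_2+S$ on $Z_2$. By (c) it is ample on $X_0$, hence on the nearby fibers, where it equals $-mK_X$. Finally consider the sequence
\begin{equation}\label{eq: sections}
0\to \OO_{Z_1}(H_1-S)\oplus\OO_{Z_2}(H_2-S)\to\omega_{X_0}\inv\to\OO_S(H)\to0.
\end{equation}
Since $H_i-S=K_{Z_i}+2H_i$, the outer terms have no higher cohomology by Kawamata--Viehweg vanishing. Therefore every section of $H_i$ extends to $X_0$, and then to $\mathcal X$. By (b), $|-K_X|$ is free for small $t$.
\end{proof}

\subsection{Invariants of the smoothing}

We let $\rho_j\colon H^j(Z_1,\Q)\oplus H^j(Z_2,\Q)\to H^j(S,\Q)$ be the difference of the restriction maps.

\begin{prop}\label{prop: invariants}
In the situation of Theorem \ref{thm: smoothing}:
\begin{enumerate}[\rm (i)]
\item $K_X^4=H_1^4+H_2^4$ and $h^0(-K_X)=h^0(H_1-S)+h^0(H)+h^0(H_2-S)$;
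\item $b_2(X)=\dim\ker\rho_2-1$ and $b_3(X)=\dim\ker\rho_3+2\dim\coker\rho_2$;
\item $e(X)=e(Z_1)+e(Z_2)-2e(S)$ and $\chi(\Omega^1_X)=\chi(\Omega^1_{Z_1})+\chi(\Omega^1_{Z_2})-\chi(\Omega^1_S)+1$;
\item $e(Y)=e(Y_1)+e(Y_2)-48$, where $Y\in|-K_X|$ and $Y_i\in|H_i|$ are general.
\end{enumerate}
\end{prop}

\begin{proof}
Claim (i) follows from flatness and \eqref{eq: sections}.

For (ii) and (iii) we use the weight spectral sequence for the limit mixed Hodge structure on $H^j(X,\Q)$ (\cite[Ch.~11]{PS08}), which degenerates at $E_2$. Its $E_1$ terms of total degree $j$ are $H^{j-1}(S)$, $H^j(Z_1)\oplus H^j(Z_2)$ and $H^{j-1}(S)(-1)$. Taking Euler characteristics, of the whole and of the graded piece $\mathrm{Gr}^1_F$, gives (iii), because $\chi(\OO_S)=1$. The weight $j$ piece of $H^j(X)$ is $\ker\rho_j$ modulo the Gysin image of $H^{j-2}(S)$. The pieces of weight $j-1$ and $j+1$ both have the dimension of $\coker\rho_{j-1}$. Since $H^1(S,\Q)=0$ and the Gysin map is injective on $H^0(S)$, we get (ii).

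A general section of $-K_{\mathcal X}$ cuts out a semistable family with central fiber $Y_1\cup Y_2$, and $Y_1\cap Y_2\in|-K_S|$ is a K3 surface. This gives (iv).
\end{proof}

\begin{rem}
On a Fano fourfold the Riemann--Roch theorem gives $c_1^2c_2=12(h^0(-K_X)-1)-2K_X^4$ and $c_1c_3=48-12\chi(\Omega^1_X)-2e(X)$, while adjunction gives $e(Y)=c_1c_3-c_1^2c_2$. If $b_2(X)=1$, it follows that
\begin{equation}\label{eq: h22}
h^{2,2}=32+K_X^4-6h^0(-K_X)-2h^{1,2}+4h^{1,3}-\tfrac12e(Y).
\end{equation}
\end{rem}

\section{Admissible threefolds}\label{sec: threefolds}

In this section we describe the threefolds along which we are going to glue.

\subsection{Definitions and local properties}

Let $S$ be a smooth projective threefold such that $H=-K_S$ is globally generated and big, and let $\psi\colon S\to\bar S$ be the map to its anticanonical model. We set $k:=H^3$, so that $h^0(H)=\frac k2+3$.

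\begin{defn}
Let $A\in\Pic(S)$. The pair $(S,A)$ is {\em admissible} if $\psi$ is small and each of its non trivial scheme theoretic fibers is a smooth rational curve $\gamma$ with $A\gamma=1$. It is {\em nodal} if in addition $N_{\gamma|S}\cong\OO(-1)^{\oplus2}$ for all such $\gamma$. We set
$$A':=2H-A.$$
\end{defn}

\begin{rem}\label{rem: flop}
Let $(S,A)$ be admissible. The conormal bundle of $\gamma$ is globally generated of degree 2, so $N_{\gamma|S}$ is $\OO(-1)^{\oplus 2}$ or $\OO\oplus\OO(-2)$. By \cite[\S5]{Re83}, near $\psi(\gamma)$ the variety $\bar S$ has analytic equation $xy=uv$, with $u=z+w^m$, $v=z-w^m$. Its two small resolutions are the blow ups of the ideals $(x,u)$ and $(x,v)$, which are the two generators of the local class group.

In particular $A$ is generated by sections locally over $\bar S$, and $S$ is the blow up of the sheaf $\psi_*\OO_S(A)$. Blowing up $\psi_*\OO_S(-A)$ instead gives the flop $\psi'\colon S'\to\bar S$, which has the same Hodge numbers as $S$ (\cite{Ko89}). We identify $\Pic(S')$ with $\Pic(S)$; then $(S',A')$ is admissible too. Intersection numbers having $H$ as a factor are the same on $S$ and on $S'$. In the nodal case the number of flopped curves is
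\begin{equation}\label{eq: n}
n=(A'^3)_{S'}-(8H^3-12H^2A+6HA^2-A^3)_S.
\end{equation}
\end{rem}

\begin{lem}\label{lem: criterion}
Assume that $\psi$ is small and that $A$ is positive on the curves that it contracts. If $H^1(S,H-A)=0$ and there is a smooth $T\in|H|$ with $H^1(T,jH-A)=0$ for all $j\ge2$, then $(S,A)$ is admissible.
\end{lem}

\begin{proof}
By induction $H^1(S,jH-A)=0$ for all $j\ge1$, hence $R^1\psi_*\OO_S(-A)=0$. Also $R^1\psi_*\OO_S=0$, and $R^2\psi_*$ vanishes on all coherent sheaves. Let $F$ be a non trivial fiber. Locally over $\bar S$ its ideal sheaf is a quotient of a free sheaf, so it has vanishing $R^1\psi_*$. It follows that $h^0(\OO_F)=1$ and $h^1(\OO_F)=h^1(\OO_F(-A))=0$. Then $0\le\chi(\OO_F(-A))=1-A\cdot[F]$, so $F$ is irreducible, generically reduced and of degree 1. It has no embedded points since $h^0(\OO_F)=1$, and it is isomorphic to $\pp^1$ since $h^1(\OO_F)=0$.
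\end{proof}

In all our examples $S=\Bl_CV$, where $V$ is a Fano threefold with $-K_V=rA$, $A$ is very ample and $C\subset V$ is a smooth curve. We write $E$ for the exceptional divisor, so $H=rA-E$.

\begin{lem}\label{lem: nodal}
Let $(\Bl_CV,A)$ be admissible, with $C$ connected of degree $>1$ and general in its component of the Hilbert scheme of $V$. Assume that $H^1(N_{\ell|V})=0$ for every line $\ell\subset V$, and that $H^1(N_{C|V}(-\zeta))=0$ for every effective divisor $\zeta$ of degree $r$ on $C$. Then the pair is nodal.
\end{lem}

\begin{proof}
A contracted curve $\gamma$ is the strict transform of a line $\ell$ such that $\zeta:=\ell\cap C$ has length $r$. Near a point of $\zeta$ choose coordinates with $\ell=\{y=z=0\}$ and $C=\{y-x^m=z=0\}$. Then $\gamma=\{y=z_1=0\}$ in the chart $z=z_1(y-x^m)$ of $S$. So we have an exact sequence
$$0\to N_{\gamma|S}\to N_{\ell|V}\to\OO_\zeta\to0,$$
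where the last map takes the coefficient of $\partial/\partial z$ modulo $x^m$.

The pairs $(C,\gamma)$ form a scheme of finite type over the Hilbert scheme of $V$, which is smooth at $[C]$. By generic smoothness, every first order deformation of $C$ lifts to a deformation of $(C,\gamma)$. If $C$ deforms to $\{y-x^m=\epsilon\alpha(x),\ z=\epsilon\beta(x)\}$, the chart becomes $z=\epsilon\beta+z_1(y-x^m-\epsilon\alpha)$. So the deformation of $\gamma$ gives a section of $N_{\ell|V}$ whose image in $\OO_\zeta$ is the class of $\beta$. This class is arbitrary, because $H^0(N_{C|V})\to H^0(N_{C|V}|_\zeta)$ is surjective. Hence $H^1(N_{\gamma|S})$ injects into $H^1(N_{\ell|V})=0$.
\end{proof}

\subsection{Examples}

We need thirteen admissible pairs $S_1,\dots,S_{13}$. Their numerical data are in Table \ref{tab: threefolds}, where $d$ and $g$ are the degree and genus of $C$ and $\Delta:=(H^2A)^2-k\,HA^2$.

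\begin{table}[ht]
\caption{The threefolds $S=\Bl_CV$}\label{tab: threefolds}
\begin{tabular}{l|cc|rrrrrr}
 & $V$ & $(d,g)$ & $k$ & $H^2A$ & $HA^2$ & $A^3$ & $HA'^2$ & $\Delta$\\ \hline
$S_1$ & $V_5$ & $(6,0)$ & 14 & 14 & 10 & 5 & 10 & 56\\
$S_2$ & $V_5$ & $(7,1)$ & 12 & 13 & 10 & 5 & 6 & 49\\
$S_3$ & $V_5$ & $(8,2)$ & 10 & 12 & 10 & 5 & 2 & 44\\
$S_4$ & $Q$ & $(8,3)$ & 10 & 10 & 6 & 2 & 6 & 40\\
$S_5$ & $V_5$ & $(9,3)$ & 8 & 11 & 10 & 5 & $-2$ & 41\\
$S_6$ & $V_4$ & $(6,1)$ & 8 & 10 & 8 & 4 & 0 & 36\\
$S_7$ & $Q$ & $(9,5)$ & 8 & 9 & 6 & 2 & 2 & 33\\
$S_8$ & $V_4$ & $(7,2)$ & 6 & 9 & 8 & 4 & $-4$ & 33\\
$S_9$ & $V_3$ & $(4,0)$ & 6 & 8 & 6 & 3 & $-2$ & 28\\
$S_{10}$ & $Q$ & $(10,7)$ & 6 & 8 & 6 & 2 & $-2$ & 28\\ \hline
$S_{11}$ & $U_{22}$ & $(2,0)$ & 16 & 20 & 22 & 22 & 6 & \\
$S_{12}$ & $U_{18}$ & $(2,0)$ & 12 & 16 & 18 & 18 & 2 & \\
$S_{13}$ & $V_4$ & two conics & 12 & 12 & 8 & 4 & 8 &
\end{tabular}
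\end{table}

\begin{prop}\label{prop: list}
For each of the first ten rows of Table \ref{tab: threefolds} there are a threefold $V$ and a smooth connected curve $C\subset V$ as indicated such that:
\begin{enumerate}[\rm (i)]
\item $(S,A)$ is admissible, $H^i(S,jH-A)=0$ for $i>0$ and $j\ge0$, $h^0(H-A)=0$ and $h^0(2H-A)=2+\frac12HA'^2$;
\item $S_1,\dots,S_4$ are nodal, and $|A'|$ defines a morphism on their flops. It is the blow up of a smooth curve of genus $g$ in $V_5$ for $S_1'$, the blow up of a smooth curve of genus $g$ in $Q$ for $S_2'$ and $S_4'$, and a conic bundle over $\pp^2$ with quartic discriminant for $S_3'$;
\item $H$ embeds $\bar S$ as a complete intersection of type $(2,3)$ if $k=6$, as a complete intersection of type $(2,2,2)$ if $k=8$, and as a quadric section of $W_5$ if $k=10$.
\end{enumerate}
\end{prop}

Weak Fano threefolds of Picard number two have been studied extensively (\cite{Ta89}, \cite{JPR11}, \cite{CM13}, \cite{ACM17}). Since we need precise information on the flopping curves and on $\bar S$, we prove Proposition \ref{prop: list} in Appendix \ref{app: A}.

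\begin{ex}[$S_{11}$ and $S_{12}$]\label{ex: takeuchi}
Let $V$ be a general $U_{22}$ or $U_{18}$ and let $C\subset V$ be a general conic. Then $N_{C|V}\cong\OO^{\oplus2}$, and every line of $V$ has normal bundle $\OO\oplus\OO(-1)$ (\cite[\S4.2]{IP99}). By Takeuchi's theorem (\cite{Ta89}, \cite[\S4.4]{IP99}), $H$ is globally generated and big, $\psi$ is small, and $A'=A-2E$ defines a morphism on the flop. For $U_{22}$ this is the blow up of a smooth rational sextic in $Q$. For $U_{18}$ it is a conic bundle over $\pp^2$ with quartic discriminant.

The line bundle $H-A=-E$ has no cohomology. A general $T\in|H|$ misses the flopping curves, so $jH-A=A'+(j-2)H$ is nef and big on $T$ for $j\ge2$. By Lemmas \ref{lem: criterion} and \ref{lem: nodal}, $(S,A)$ is admissible and nodal.
\end{ex}

\begin{ex}[$S_{13}$]\label{ex: two-conics}
Let $x$, $y$ be two triples of variables. Take general quadratic forms $q_1(x)$, $q_2(y)$ and general bilinear forms $b_1(x,y)$, $b_2(x,y)$, and set $V:=\{q_1+b_1=q_2+b_2=0\}\subset\pp^5$. The planes $\{y=0\}$ and $\{x=0\}$ cut $V$ in two disjoint smooth conics, whose union we call $C$. The variety $V$ is smooth along $C$ because the $b_i$ are non degenerate, and elsewhere by Bertini's theorem.

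The blow up of $\pp^5$ along the two planes is a $\pp^1$-bundle over $\pp^2\times\pp^2$, mapping to $\pp^5$ by $(x,y;s:t)\mapsto(sx:ty)$. In it $S$ has equations
$$sq_1+tb_1=sb_2+tq_2=0,$$
and $H$ is the pull back of $\OO(1,1)$. So $\bar S=\{q_1q_2=b_1b_2\}\subset\pp^2\times\pp^2$, and $\psi$ contracts 8 curves of $A$-degree 1 to the nodes $\{q_1=q_2=b_1=b_2=0\}$. Hence $(S,A)$ is admissible and nodal.

The flop $S'$ is obtained by exchanging $b_1$ and $b_2$. On $\bar S$ we have $A=\OO(1,0)+\{b_1=q_2=0\}$, and the analogous class for $S'$ is $\OO(1,0)+\{b_2=q_2=0\}$. Their sum is $\OO(2,2)=2H$. So $(S',A')$ is a pair of the same kind as $(S,A)$.
\end{ex}

\section{Caps}\label{sec: caps}

Throughout this section $(S,A)$ is an admissible pair.

\subsection{Generalities}

\begin{defn}
A {\em cap} of $(S,A)$ is a smooth projective fourfold $Z$ containing $S$, with a morphism $\phi\colon Z\to B$ to a projective variety, such that:
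\begin{enumerate}[\rm (a)]
\item $A$ is the restriction of the pull back, still denoted by $A$, of a very ample line bundle on $B$;
\item $S$ is $\phi$-ample and $-K_Z=2S+A$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem: cap}
Let $Z$ be a cap and set $H_Z:=-(K_Z+S)=S+A$. Then:
\begin{enumerate}[\rm (i)]
\item $N_{S|Z}=H-A$ and $H_Z^4=(A^4)_Z+(A^3+HA^2+H^2A+H^3)_S$;
\item $H_Z$ is globally generated, and it has degree zero exactly on the curves contracted by $\psi$; in particular it is lef;
\item $mH_Z-S$ is ample for $m\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (i) follows from $S=H_Z-A$. On a curve not contained in $S$ the degrees of $S$ and $A$ are non negative and not both zero. So $H_Z$ is nef, it has degree zero only on the curves contracted by $\psi$, and it is big by (i). Then $H^1(H_Z-S)=H^1(K_Z+2H_Z)=0$, so $|H_Z|$ has no base points on $S$. It has none outside $S$ because $|A|$ is free. This proves (ii), and (iii) follows since $S\gamma=-1$ for each of the finitely many contracted curves $\gamma$.
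\end{proof}

\subsection{Three explicit constructions}

In each of the following cases $\phi_*\OO_Z=\OO_B$, so that $h^0(H_Z-S)=h^0(B,A)$.

\begin{ex}[type B]\label{ex: B}
Let $S=\Bl_CV$ with $V=Q$ or $V=V_i$. Let $W=\pp^4$ in the first case. In the second case let $W$ be a fourfold $W_i$ having $V$ as a hyperplane section. Then $V\in|(r-1)A|$ and $-K_W=(2r-1)A$. On $Z:=\Bl_CW$, with exceptional divisor $E$, we have $S=(r-1)A-E$ and $-K_Z=(2r-1)A-2E$. So $Z\to W$ is a cap.

The restriction $H^j(Z,\Q)\to H^j(S,\Q)$ is an isomorphism for $j=2$. For $j=3$ it is the inclusion of $H^1(C)$ in $H^1(C)\oplus H^3(V)$. Moreover $e(Z)=e(W)+2e(C)$ and $h^{1,3}(Z)=h^{1,3}(W)$.
\end{ex}

\begin{ex}[type P]\label{ex: P}
Let $S=\Bl_CV$ with $C$ a disjoint union of conics, and set $L:=-K_V-A$. Then $\det N_{C|V}\cong L|_C$ and $H^2(V,-L)=0$. By the Hartshorne--Serre correspondence (cf.~\cite{Ar07}) there is a rank 2 vector bundle $\mathcal E$ on $V$ with an exact sequence
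$$0\to\OO_V\to\mathcal E\to\mathcal I_C\otimes L\to0.$$
On $Z:=\pp(\mathcal E)$ the corresponding section of $\OO(1)$ vanishes on $\pp(\mathcal I_C\otimes L)=S$, and $-K_Z=2S-K_V-L=2S+A$. So $Z\to V$ is a cap.

The restriction maps $H^2(Z,\Q)$ isomorphically onto the span of $A$ and $H$, and it is an isomorphism on $H^3$. Moreover $e(Z)=2e(V)$ and $h^{1,3}(Z)=0$.
\end{ex}

\begin{ex}[type D]\label{ex: D}
Let $\pi\colon S\to\pp^2$ be a conic bundle with quartic discriminant and let $A=\pi^*\OO(1)$. Embed $S$ in $P:=\pp(\pi_*\OO_S(H))$, let $\xi$ be the tautological class and set $c:=c_1(\pi_*\OO_S(H))$. We have $-K_P=3\xi+(3-c)A$, hence $S=2\xi+(3-c)A$ by adjunction. So the discriminant has degree $9-c$, that is, $c=5$. Thus $S\in|2L|$ with $L:=\xi-A$.

Let $f\colon Z\to P$ be the double cover branched on $S$, and identify $S$ with the ramification divisor, which has class $f^*L$. Then $-K_Z=f^*(2\xi-A)=2S+A$, so $Z\to\pp^2$ is a cap.

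We have $f_*\OO_Z=\OO_P\oplus L\inv$ and $f_*\Omega^1_Z=\Omega^1_P\oplus(\Omega^1_P(\log S)\otimes L\inv)$ (\cite[Lemma 3.16]{EV92}). The sheaves $L\inv$ and $\Omega^1_P\otimes L\inv$ have no cohomology on the fibers of $P\to\pp^2$. The sheaf $L^{-3}=\OO_P(K_P+A)$ has no cohomology because $\OO_{\pp^2}(-2)$ has none. So $L\inv|_S$ and $\Omega^1_P(\log S)\otimes L\inv$ have no cohomology either. It follows that $b_2(Z)=2$ and $b_3(Z)=h^{1,3}(Z)=0$. Again $H^2(Z,\Q)$ restricts isomorphically to the span of $A$ and $H$, and $e(Z)=18-e(S)$.
\end{ex}

\section{Constructing the Fano fourfolds}\label{sec: construction}

In this section $(S,A)$ is an admissible pair and $Z_1$ is a cap of it. By Lemma \ref{lem: cap}, in order to apply Theorem \ref{thm: smoothing} we need a smooth projective fourfold $Z_2\supset S$ with the following properties:
\begin{equation}\label{eq: star}
\begin{gathered}
N_{S|Z_2}=A-H,\qquad H_2 \text{ is globally generated and lef},\\
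mH_2+S\text{ is ample for } m\gg0.
\end{gathered}
\end{equation}
We give two ways of finding one.

\subsection{Gluing two caps}

If $Z'$ is a cap of the flop $(S',A')$, then $N_{S'|Z'}=H-A'=A-H$ is the required class, but on $S'$ instead of $S$. This is corrected by a flip.

\begin{prop}\label{prop: flip}
Let $(S,A)$ be nodal, with $n$ flopping curves, and let $Z'$ be a cap of $(S',A')$. Then there is a fourfold $Z_2\supset S$ satisfying \eqref{eq: star} and such that:
\begin{enumerate}[\rm (i)]
\item $H_2^4=H_{Z'}^4$ and $h^0(H_2-S)=h^0(H_{Z'}-S')$;
\item $h^{2,2}(Z_2)=h^{2,2}(Z')+n$, and the other Hodge numbers of $Z_2$ and $Z'$ agree;
\item for $j=2,3$ the restriction $H^j(Z_2)\to H^j(S)$ is identified with $H^j(Z')\to H^j(S')$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma'\subset S'$ be a flopped curve. Since $S'\gamma'=-1$, we have $N_{\gamma'|Z'}\cong\OO(-1)^{\oplus3}$. Let $\wt Z$ be the blow up of $Z'$ along the $n$ curves $\gamma'$. Each exceptional divisor is $\gamma'\times\pp^2$, with normal bundle $\OO(-1,-1)$. By \cite{FN71}, $\wt Z$ is also the blow up of a compact complex manifold $Z_2$ along $n$ disjoint planes.

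The strict transform $\wt S$ of $S'$ is the blow up of $S'$ along the curves $\gamma'$. It meets $\gamma'\times\pp^2$ transversally in $\gamma'\times\lambda$, where $\lambda$ is a line. So $\wt S$ is the pull back of a divisor of $Z_2$ which meets each plane in a reduced line, and is therefore smooth. This divisor is obtained from $\wt S$ by contracting the quadrics $\gamma'\times\lambda$ to $\lambda$, so it is isomorphic to $S$. Its normal bundle is $A-H$, since this holds outside the flopping curves.

By Lemma \ref{lem: cap}, $H_{Z'}$ is the pull back of an ample and globally generated line bundle via the contraction $Z'\to\bar Z'$ of the curves $\gamma'$. The map $\wt Z\to\bar Z'$ factors through a map $Z_2\to\bar Z'$ that contracts exactly the $n$ planes, and $H_2$ is the pull back of the same line bundle. The divisor $S$ is ample on the planes. Hence $mH_2+S$ is ample for $m\gg0$, $Z_2$ is projective and $H_2$ is lef.

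Claim (i) and the case $j=2$ of (iii) hold because $(Z_2,S)$ and $(Z',S')$ are isomorphic in codimension one over $\bar Z'$. The remaining claims follow from the blow up formula, applied to $\wt Z$ and $\wt S$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm: main}, Nos.~1--8]
We take $S$, a cap $Z_1$ of $(S,A)$ and a cap $Z'$ of $(S',A')$ as in Table \ref{tab: I}. The pairs are nodal, and the caps exist, by Proposition \ref{prop: list} (ii) and Examples \ref{ex: takeuchi} and \ref{ex: two-conics}. Proposition \ref{prop: flip} and Theorem \ref{thm: smoothing} give a Fano fourfold $X$ with $|-K_X|$ free. The entries of the table come from Proposition \ref{prop: invariants}, Lemma \ref{lem: cap} (i) and \eqref{eq: n}, using $H^2A'=2k-H^2A$.

\begin{table}[ht]
\caption{Gluing two caps}\label{tab: I}
\begin{tabular}{r|cc|ccc}
No. & $S$ & $Z_1,Z'$ & $K_X^4$ & $h^0(-K_X)$ & $e(Z_1)+e(Z')+n-2e(S)$\\ \hline
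1 & $S_{11}$ & P, B & $80+37$ & $14+11+5$ & $8+9+4-12=9$\\
2 & $S_{1}$ & B, B & $48+48$ & $8+10+8$ & $10+10+6-12=14$\\
3 & $S_{12}$ & P, D & $64+22$ & $12+9+3$ & $0+16+6-4=18$\\
4 & $S_{2}$ & B, B & $45+32$ & $8+9+5$ & $6+5+7-8=10$\\
5 & $S_{13}$ & P, B & $36+40$ & $6+9+7$ & $0+20+8-8=20$\\
6 & $S_{13}$ & P, P & $36+36$ & $6+9+6$ & $0+0+8-8=0$\\
7 & $S_{3}$ & B, D & $42+20$ & $8+8+3$ & $2+16+9-4=23$\\
8 & $S_{4}$ & B, B & $29+29$ & $5+8+5$ & $-3-3+8-0=2$
\end{tabular}
\end{table}

In every case $H^2(Z_1)$ and $H^2(Z_2)$ inject into $H^2(S)$, and the two images intersect in the span of $A$ and $H$. So $\dim\ker\rho_2=2$ and $b_2(X)=1$. The map $\rho_2$ is surjective, except for No.~6, where its cokernel has dimension 1.

In every case $H^3(Z_1)\to H^3(S)$ is an isomorphism, so $\dim\ker\rho_3=b_3(Z')$. This number is $2,4,6$ for Nos.~4, 6, 8 respectively, and $0$ otherwise. This gives $h^{1,2}(X)$. All the caps have $h^{1,3}=0$, and the formula for $\chi(\Omega^1_X)$ gives $h^{1,3}(X)=0$. Then $h^{2,2}(X)=e(X)-4+4h^{1,2}(X)$, and $e(Y)$ is given by \eqref{eq: h22}.

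It remains to show that $K_X$ is not divisible. The only degree in Table \ref{tab: main} that is divisible by a fourth power $>1$ is 96. If $-K_X=2L$, then Riemann--Roch and Kodaira vanishing give $h^0(-K_X)=2L^4+15$. For $L^4=6$ this is 27, while No.~2 has $h^0(-K_X)=26$.
\end{proof}

\subsection{Gluing a cap to a blow up}

Here $S$ is one of $S_3,\dots,S_{10}$. We fix an integer $a$, with $a=2$ if $k\le8$ and $a\in\{1,2\}$ if $k=10$. We are going to embed $\bar S$ in a smooth fourfold $M$, and to recover $S$ by blowing up a surface in $M$.

\begin{lem}\label{lem: M}
There is a smooth fourfold $M$, with hyperplane class $H$, such that $-K_M=(a+1)H$ and $\bar S\in|aH|$. If $a=2$ then $M=W_{k/2}$. If $a=1$ then $M$ is a Gushel--Mukai fourfold, namely a quadric section of a smooth hyperplane section $G$ of $\Gr(2,5)$.
\end{lem}

\begin{proof}
We use Proposition \ref{prop: list} (iii), which settles the case $k=10$, $a=2$. For $k=6$ we take a general cubic containing $\bar S$, and for $k=8$ the intersection of two general quadrics containing $\bar S$. For $k=10$, $a=1$ we choose $G\supset W_5$ and take a general quadric section of $G$ containing $\bar S$.

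The fourfold $M$ is smooth outside $\bar S$ by Bertini's theorem. It is smooth at the smooth points of $\bar S$, because $\bar S$ is a Cartier divisor on it. The singular points of $\bar S$ are finitely many and have embedding dimension 4, so a general $M$ is smooth there as well.
\end{proof}

\begin{lem}\label{lem: Sigma}
A general $\Sigma\in|(a+1)H-A|$ on $S'$ is a smooth connected surface with $q(\Sigma)=0$ and $p_g(\Sigma)=h^0(aH-A)$, and $\psi'$ embeds it in $\bar S$.
\end{lem}

\begin{proof}
Set $\mathcal G:=\psi_*\OO_S(-A)=\psi'_*\OO_{S'}(-A)$. The higher direct images of $-A$ vanish on both sides: on $S$ by Proposition \ref{prop: list} (i), and on $S'$ because $-A$ is $\psi'$-ample. So for $i>0$ and $j\ge0$
$$H^i(S',jH-A)=H^i(\bar S,\mathcal G(j))=H^i(S,jH-A)=0.$$
In particular $\mathcal G$ is 3-regular, hence $\mathcal G(3)$ is globally generated. By Remark \ref{rem: flop}, applied to $(S',A')$, the system $|3H-A|$ is then free on $S'$. If $k=10$ the system $|2H-A|$ is also free on $S'$, by Proposition \ref{prop: list} (ii).

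Therefore $\Sigma$ is smooth and meets every non trivial fiber of $\psi'$ in one reduced point, so $\psi'|_\Sigma$ is a closed embedding. The sequence
$$0\to\omega_{S'}\to\OO_{S'}(aH-A)\to\omega_\Sigma\to0$$
gives $h^0(\omega_\Sigma)=h^0(aH-A)$, $h^1(\omega_\Sigma)=0$ and $h^2(\omega_\Sigma)=1$.
\end{proof}

\begin{prop}\label{prop: blow-up}
The strict transform of $\bar S$ in $Z_2:=\Bl_\Sigma M$ is isomorphic to $S$, and \eqref{eq: star} holds.
\end{prop}

\begin{proof}
The ideal sheaf of $\Sigma$ in $\bar S$ is $\psi_*\OO_S(A-(a+1)H)$. By Remark \ref{rem: flop} its blow up is $S$. Let $F\subset Z_2$ be the exceptional divisor. Then $S=aH-F$ and $-K_{Z_2}=(a+1)H-F$, so $H_2$ is the pull back of the hyperplane class of $M$. It is lef because $\Sigma$ has codimension 2, and $mH_2+S$ is ample for $m\gg0$ because $-F$ is relatively ample. Finally $F|_S=(a+1)H-A$, since this holds outside the flopping curves. Hence $N_{S|Z_2}=A-H$.
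\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm: main}, Nos.~9--18]
We take $S$ and $a$ as in Table \ref{tab: II}, the cap $Z_1=\Bl_CW$ of type B, and $Z_2$ as in Proposition \ref{prop: blow-up}. Theorem \ref{thm: smoothing} gives a Fano fourfold $X$ with $|-K_X|$ free, whose invariants we compute by Proposition \ref{prop: invariants}.

We have $b_2(M)=1$ and $b_3(M)=0$, so $b_2(Z_2)=2$ and $b_3(Z_2)=0$ by Lemma \ref{lem: Sigma}. By Example \ref{ex: B}, $\rho_2$ is surjective with a two-dimensional kernel and $\rho_3$ is injective. Hence $b_2(X)=1$ and $b_3(X)=0$. Moreover $H_2^4=k/a$, and $h^0(H_2-S)$ is $1$ for $a=1$ and $0$ for $a=2$. None of the resulting degrees is divisible by a fourth power $>1$, so $X$ is prime.

The formula for $\chi(\Omega^1_X)$ becomes
$$h^{1,3}(X)=h^{1,3}(W)+h^{1,2}(V)+h^{1,3}(M)+p_g(\Sigma).$$
Here $p_g(\Sigma)$ is given by Proposition \ref{prop: list} (i), and a Gushel--Mukai fourfold has $h^{1,3}=1$.

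Next we compute $e(Y)$. Since $H_1=rA-E$ is globally generated, the hypersurfaces of degree $r$ through $C$ generate the rank 3 bundle $N_{C|W}^\vee(r)$. So the general one is smooth along $C$, and $Y_1$ is the blow up along $C$ of a smooth member of $|rA|$ on $W$. For $V=Q,V_3,V_4,V_5$ this member is $V_3,U_6,U_8,U_{10}$, with Euler number $-6,-36,-24,-16$, and $e(Y_1)$ is obtained by adding $2-2g$.

The threefold $Y_2$ is the blow up of a hyperplane section of $M$ along a hyperplane section $\Gamma$ of $\Sigma$. The former is $U_{10}$ if $a=1$ and $V_{k/2}$ if $a=2$. The curve $\Gamma$ lies on a K3 surface in $|H|$, so $e(\Gamma)=-H((a+1)H-A)^2$. This gives the last column of Table \ref{tab: II}, and $h^{2,2}(X)$ follows from \eqref{eq: h22}.
\end{proof}

\begin{table}[ht]
\caption{Gluing a cap to a blow up}\label{tab: II}
\begin{tabular}{r|cc|cccc}
No. & $S$ & $a$ & $K_X^4$ & $h^0(-K_X)$ & $h^{1,3}(X)$ & $e(Y_1),\ e(Y_2)$\\ \hline
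9 & $S_3$ & 1 & $42+10$ & $8+8+1$ & $0+0+1+0$ & $-18,\ -18$\\
10 & $S_3$ & 2 & $42+5$ & $8+8$ & $0+0+0+3$ & $-18,\ -24$\\
11 & $S_5$ & 2 & $39+4$ & $8+7$ & $0+0+0+1$ & $-20,\ -16$\\
12 & $S_4$ & 1 & $29+10$ & $5+8+1$ & $0+0+1+0$ & $-10,\ -22$\\
13 & $S_6$ & 2 & $34+4$ & $7+7$ & $0+2+0+2$ & $-24,\ -20$\\
14 & $S_4$ & 2 & $29+5$ & $5+8$ & $0+0+0+5$ & $-10,\ -32$\\
15 & $S_8$ & 2 & $31+3$ & $7+6$ & $0+2+1+0$ & $-26,\ -14$\\
16 & $S_7$ & 2 & $26+4$ & $5+7$ & $0+0+0+3$ & $-14,\ -24$\\
17 & $S_9$ & 2 & $26+3$ & $6+6$ & $1+5+1+1$ & $-34,\ -18$\\
18 & $S_{10}$ & 2 & $23+3$ & $5+6$ & $0+0+1+1$ & $-18,\ -18$
\end{tabular}
\end{table}

\begin{rem}
By the Lefschetz theorem each $Y$ is a simply connected Calabi--Yau threefold whose Picard group is generated by $L:=-K_X|_Y$. For No.~17 one gets $(L^3,c_2L,e)=(29,74,-100)$. A threefold with these invariants was predicted from mirror symmetry by van Enckevort and van Straten (\cite{ES06}), and is marked as conjectural in the list of \cite{Ka15}.
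\end{rem}

\appendix
\section{Proof of Proposition \ref{prop: list}}\label{app: A}

We fix one of the first ten rows of Table \ref{tab: threefolds}. Following the method of \cite{CM13} and \cite{ACM17}, we first construct an anticanonical K3 surface of Picard number two.

\subsection{The K3 surface}

Let $\nu\ge2$, $d>0$ and $0\le g<d^2/4\nu$, with $(d,g)\ne(2\nu+1,\nu+1)$. By \cite[Thm.~1.1]{Kn02} there is a K3 surface $T\subset\pp^{\nu+1}$ of degree $2\nu$, containing a smooth connected curve $C$ of degree $d$ and genus $g$, such that $\Pic(T)=\Z A\oplus\Z C$, where $A$ is the hyperplane class. We apply this with $2\nu$ equal to the entry $HA^2$ of the table.

On $T$ we set $H:=rA-C$ and $A':=2H-A$. The products $H^2$, $HA$, $A^2$, $A'^2$ on $T$ are the entries $k$, $H^2A$, $HA^2$, $HA'^2$ of the table. In every row
\begin{equation}\label{eq: lattice}
(H-A)^2=-4,\qquad H(H-A)\le0<A(H-A),\qquad \Delta>2k,
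\end{equation}
and $HA'$, $AA'$ and $(3H-A)^2$ are positive. Two classes $D_1$, $D_2$ spanning a sublattice of index $m$ satisfy
\begin{equation}\label{eq: disc}
(D_1D_2)^2-D_1^2D_2^2=m^2\Delta.
\end{equation}

\begin{lem}\label{lem: K3}
The class $H$ is ample, and so is $A'$ if $A'^2>0$. The class $H-A$ has no cohomology, and $h^1(A')=h^2(A')=0$.
\end{lem}

\begin{proof}
Let $\delta=pH+mA$ be a class with $\delta^2=-2$. By \eqref{eq: disc} we have $(H\delta)^2=m^2\Delta-2k>0$, and we choose the sign of $\delta$ so that $H\delta>0$. If $m=\pm1$, then $\delta=\pm(jH-A)$ for some $j$. The convex function $j\mapsto(jH-A)^2$ is positive at $0$ and at $3$, and equals $-4$ at $1$. So in this case $A'^2=-2$ and $\delta=A'$.

Let $D$ be $A$ or $A'$, and assume that $D^2>0$ and $D\delta\le0$. We have $k\,D\delta=(HD)(H\delta)\mp m\Delta$ and $(HD)^2=\Delta+kD^2$. Hence $(\Delta+kD^2)(m^2\Delta-2k)\le m^2\Delta^2$, that is,
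$$m^2\le \frac2{D^2}+\frac{2k}\Delta<2.$$
So $\delta=A'$ and $D=A$, contradicting $AA'>0$. Therefore $H$, $A$ and (if $A'^2>0$) $A'$ lie in the interior of the same Weyl chamber, which is the ample cone.

By \eqref{eq: lattice} neither $H-A$ nor $A-H$ is effective, and $\chi(H-A)=0$. It remains to consider $A'$ when $A'^2\le0$. We have $h^2(A')=0$ because $HA'>0$. Since $(HA')^2\le\Delta<4\Delta-2k$, a $(-2)$-curve contained in a member of $|A'|$ has $m=\pm1$, hence has class $A'$. So $|A'|$ is empty if $A'^2=-4$, it consists of one $(-2)$-curve if $A'^2=-2$, and it is an elliptic pencil if $A'^2=0$. In all cases $h^0(A')=\chi(A')$.
\end{proof}

We recall the following consequence of \cite[Thm.~2.3 and its proof]{DK18}. Consider a normal, arithmetically Gorenstein variety whose curve section is a smooth canonical curve of genus 6 cut out by quadrics. Then it is a quadric section of a linear section, called its {\em hull}, of a cone over $\Gr(2,5)$, and this presentation is canonical. If the variety is smooth, then either its hull is a linear section of $\Gr(2,5)$, or it is a double cover of a smooth linear section of $\Gr(2,5)$.

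\begin{lem}\label{lem: models}
Let $D$ be $A$ or $H$. Then $D$ embeds $T$ as a projectively normal surface, which is the intersection of a smooth quadric and a cubic if $D^2=6$, an intersection of three quadrics if $D^2=8$, and a quadric section of $V_5$ if $D^2=10$. If $A'^2>0$, then $|A'|$ is free.
\end{lem}

\begin{proof}
By \eqref{eq: disc} an elliptic curve on $T$ has degree $\ge\sqrt\Delta>5$ with respect to any ample class, and no pair of classes has $(D_1D_2)^2-D_1^2D_2^2=5$. Moreover $D$ is primitive. This excludes all the exceptions in the theorems of Saint-Donat (\cite{SD74}). So ample systems on $T$ are free, $D$ gives a projectively normal embedding, and the ideal is generated by quadrics if $D^2\ge8$. If $D^2=6$ the quadric containing $T$ is smooth, since otherwise its planes would cut a pencil of cubic curves on $T$.

Let $D^2=10$. Having Picard number 2, $T$ is not a double cover of a quintic del Pezzo surface. So its hull is cut out in $\Gr(2,5)$ by a net of skew forms, and it is smooth unless the net contains a form $\lambda_1\wedge\lambda_2$ of rank 2. Assume that it does. Then the map $(\lambda_1,\lambda_2)\colon\C^5\to\C^2$ has rank $\le1$ on the subspaces parametrized by $T$. It has rank 0 only at the singular points of the hyperplane section defined by $\lambda_1\wedge\lambda_2$, and these are not on the smooth complete intersection $T$. Taking images we get a morphism $T\to\pp^1$. It is not constant, because $T$ spans a $\pp^6$ and so is not contained in a $\Gr(2,4)$. The class $F$ of a fiber is then isotropic. A general fiber is contained in a $\Gr(2,4)\subset\pp^5$, where it lies on the Pl\"ucker quadric, on the two remaining hyperplanes of the net and on the quadric defining $T$. These equations cut out $T\cap\Gr(2,4)$, which is a curve, so $DF\le4$. This is a contradiction.
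\end{proof}

\subsection{Proof of (i)}

By Lemma \ref{lem: models} and Bertini's theorem, $T$ is an anticanonical divisor of a smooth threefold $V$ of the type given in the table. Set $S:=\Bl_CV$. The strict transform of $T$ is isomorphic to $T$ and belongs to $|-K_S|$. The restriction $\Pic(S)\to\Pic(T)$ is an isomorphism, and it takes $-K_S$ to $H$.

Since $H^1(\OO_S)=0$, the class $H=-K_S$ is globally generated, and $H^3=k>0$. A divisor $\Gamma$ contracted by $\psi$ would satisfy $H^2\Gamma=0$. As $H$ is ample on $T$, this would give $\Gamma|_T=0$, which is impossible. So $\psi$ is small. The curves of $A$-degree zero are the fibers of the blow up, and they are not contracted by $\psi$.

By Lemma \ref{lem: K3}, $\OO_T(-A)$ is 3-regular with respect to $H$, and $H^i(T,jH-A)=0$ for $i>0$, $j\ge1$. Since $r\ge2$, the sheaf $\OO_S(-A)$ has no cohomology. The sequences
$$0\to\OO_S((j-1)H-A)\to\OO_S(jH-A)\to\OO_T(jH-A)\to0$$
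now give the stated vanishing, $h^0(S,H-A)=0$, and an isomorphism
\begin{equation}\label{eq: restr}
H^0(S,A')\cong H^0(T,A').
\end{equation}
The pair $(S,A)$ is admissible by Lemma \ref{lem: criterion}.

\subsection{Proof of (ii)}

In these four rows $|A'|$ is free on $T$. By \eqref{eq: restr} the base locus of $|A'|$ is disjoint from $T$, both on $S$ and on $S'$. So any curve in it has $H$-degree zero.

We claim that $H^1(N_{C|V}(-\zeta))=0$ for every effective divisor $\zeta$ of degree $r$. Otherwise there is a nonzero map $N_{C|V}\to\omega_C(\zeta)$. Since $\deg N_{C|V}=rd+2g-2$, its kernel is a line subbundle of degree $\ge rd-r$. The corresponding section $\sigma$ of $E\to C$ has $E\sigma\ge rd-r$ and $A\sigma=d$. So $H\sigma\le r$ and $A'\sigma\le2r-d<0$. Then $\sigma$ is contracted by $\psi$, hence $A\sigma=1$, a contradiction.

In particular the Hilbert scheme of $V$ is smooth at $[C]$. Since $H^1(S,H)=0$, the surface $T$ follows any small deformation of $C$, and for a very general deformation its Picard lattice does not change. So we may assume that $C$ is very general, and everything proved so far still holds. The normal bundle of a line of $V$ has degree $r-2\ge0$ and summands of degree $\le1$, so it has no $H^1$. By Lemma \ref{lem: nodal}, $(S,A)$ is nodal.

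On $S$ we have $A'^3=-1,-5,-9,-6$ in the four rows, so $A'$ is not nef and $\psi$ is not an isomorphism. On $S'$ the class $A'$ is nef, because it is positive on the flopped curves. These span one extremal ray of $S'$. The other ray $R$ is $K$-negative, and we use Mori's classification of its contraction (\cite{Mo82}, \cite[\S1.4]{IP99}).

If $R$ has length $\ge2$, the contraction is the blow up of a smooth point, a $\pp^1$-bundle over $\pp^2$, or a fibration in quadrics or planes over $\pp^1$. Let $D$ be the exceptional divisor in the first case, and the pull back of $\OO(1)$ in the others. Then $(H^2D)^2-k\,HD^2$ equals $16+2k$, $144-2k$, $64$ or $81$ respectively. None of these numbers has the form $m^2\Delta$, against \eqref{eq: disc}. So $R$ is spanned by a curve $\ell$ with $H\ell=1$. If $A'\ell>0$, then $A'-H=H-A$ is non negative on both rays, hence nef, contradicting $H(H-A)^2=-4$. So $A'\ell=0$. Being primitive, $A'$ is the pull back of the ample generator of the target of the contraction.

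Since $A'$ is ample on $T$, the target is not a curve and no divisor is contracted to a point. Two cases remain. The first is a conic bundle over $\pp^2$; then $HA'^2=2$, and the discriminant has degree $12-H^2A'$. The second is the blow up of a smooth curve in a smooth Fano threefold $V'$ of index $r'$. Then the exceptional divisor has class $r'A'-H$, and $HA'^2=r'A'^3$. We have $r'\ge2$, because $h^0(H-A)=0$. Moreover $h^{1,2}(V')\le h^{1,2}(S)=g\le3$, so $V'$ is not a del Pezzo threefold of degree 1 or 3.

Therefore $HA'^2=10$ gives $V'=V_5$ and $HA'^2=6$ gives $V'=Q$. In both cases the curve has genus $h^{1,2}(S')=g$. The value $HA'^2=2$ gives a conic bundle with discriminant of degree $12-8=4$.

\subsection{Proof of (iii)}

Since $H^1(S,jH)=0$ for all $j$, the quotient of the anticanonical ring of $S$ by the equation of $T$ is the section ring of $(T,H)$. So generators and relations lift. For $k=6,8$ the claim follows from Lemma \ref{lem: models}.

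Let $k=10$. By the result of \cite{DK18} recalled above, $\bar S$ is a quadric section of its hull, and by Lemma \ref{lem: models} the hull has a hyperplane section $V_5$. So the hull is either the cone over $V_5$, or it is cut out in $\Gr(2,5)$ by a pencil of skew forms of rank 4, in which case it is $W_5$.

Assume that it is the cone. The vertex is not on $\bar S$, which has only nodes. So $\bar S$ is a double cover of $V_5$ branched on a K3 surface of degree 10 with $n$ nodes, and this polarized surface determines $\bar S$. By \eqref{eq: n} we have $n=9$ for $S_3$ and $n=8$ for $S_4$. Hence such threefolds depend on at most $19-n\le11$ moduli.

On the other hand $S$ and $S'$ are the only projective small resolutions of $\bar S$, so $\bar S$ determines $(V,C)$ up to finitely many choices. These pairs depend on at least $rd-\dim\Aut(V)$ moduli, that is, $16-3=13$ for $S_3$ and $24-10=14$ for $S_4$. Since $C$ is very general, the hull is $W_5$. \qed

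\end{document}
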